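\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OT}{\mathcal{O}\langle T\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Parametrisation of algebraic sets in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Parametrisation theorems of Yomdin--Gromov type over local fields have so far required the characteristic to be zero or large.
We prove an analytic parametrisation theorem over every field $\Fq((t))$, with a subpolynomial number of charts, and deduce that the number of solutions modulo $t^m$ of any polynomial system over $\Fq$ has an exact exponential growth rate.
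\end{abstract}

\maketitle

\section{Introduction}

The Yomdin--Gromov lemma \cite{Y87,Gromov} covers a bounded real semialgebraic set by a controlled number of smooth images of a cube. In its analytic form \cite{Y08} one discards the points that lie within $\delta$ of a smaller set, and covers the rest by analytic images of a cube, whose number grows more slowly than any power of $1/\delta$. We consider the same problem over the field $F=\Fq((t))$ of characteristic $p$, with ring of integers $\OO=\Fq[[t]]$ and $|t|=1/q$. The sets to be covered are
\begin{equation}\label{Xdelta}
X_\delta=\{x\in\OO^n : P_1(x)=\dots=P_c(x)=0,\ |\Delta(x)|\geq\delta\}.
\end{equation}
Here $\delta=q^{-m}$ with $m\geq1$, and $n=d+c$ with $d\geq 1$ and $c\geq0$. We write $x=(x',x'')$, where $x'$ consists of the first $d$ coordinates. The $P_i$ belong to $\OO[x]$, and $\Delta=\det(\partial P/\partial x'')$. When $c=0$ we take $\Delta=1$, so that $X_\delta=\OO^n$.

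Let $\OT$ be the ring of power series in $T=(T_1,\dots,T_d)$ whose coefficients lie in $\OO$ and tend to zero. We write $\|A\|$ for the Gauss norm of a polynomial or series $A$, that is, the largest absolute value of a coefficient. A \emph{chart} is an element $\varphi$ of $\OT^n$, and its \emph{image} is $\varphi(\OO^d)$. A polynomial $f$ is \emph{level} on $\varphi$ if $f\circ\varphi\in a(1+t\OT)$ for some nonzero $a\in F$. The valuation and leading coefficient of $f$ are then constant on the image.

Hensel's lemma covers $X_\delta$ by $\delta^{-O(1)}$ charts, and the problem is to do essentially better. Over the reals, polylogarithmic bounds are available in all dimensions; see \cite{CPW,BN}. Non-archimedean parametrisation theorems were proved by Cluckers, Comte and Loeser \cite{CCL} in characteristic zero, and by Cluckers, Forey and Loeser \cite{CFL} when the residue characteristic is large in terms of the data. As is pointed out in \cite{CCL}, the obstacle in positive characteristic is that the structure of definable sets is poorly understood. There is no analogue of the cell decomposition used in \cite{Denef}, and resolution of singularities is known only up to dimension three \cite{CP}. For a fixed field $\Fq((t))$, the closest general results that we know of are the sublevel set estimates of Glazer and Hendel \cite{GH} and the effective implicit function theorems of Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKS0}. Our main result places no restriction on the characteristic or on the dimension.

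\begin{theorem}\label{main}
Let $n,b\geq1$ and $\varepsilon>0$. There are constants $C=C(q,n,b,\varepsilon)$ and $D=D(p,n,\varepsilon)$ with the following property. If $P_1,\dots,P_c,f_1,\dots,f_b\in\OO[x]$ have degree at most $b$, then $X_\delta$ is the union of the images of at most $C\delta^{-\varepsilon}$ charts $\varphi$, each of which satisfies:
\begin{enumerate}
\item[(i)] $P_1\circ\varphi=\dots=P_c\circ\varphi=0$;
\item[(ii)] for every $i$, either $f_i$ is level on $\varphi$ or $\|f_i\circ\varphi\|<\delta$;
\item[(iii)] the first $d$ components of $\varphi$ are polynomials of degree at most $D$.
\end{enumerate}
\end{theorem}

The constants do not depend on the coefficients of the polynomials, and $D$ does not even depend on their degrees. The number of charts cannot be bounded independently of $\delta$, as we shall see in Section \ref{sec:count}. The theorems of \cite{CCL,CFL}, by comparison, use a bounded number of definable maps of a fixed finite smoothness. We do not obtain that form of the lemma.

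Two consequences are worth recording. The first says that the solutions of a congruence fall into subexponentially many polynomial families, and the second applies to varieties with arbitrary singularities.

\begin{corollary}\label{cor:cong}
With $f_1,\dots,f_b$, $C$ and $D$ as in Theorem \ref{main}, the set
\[
\{x\in\OO^n : f_1(x)\equiv\dots\equiv f_b(x)\equiv0 \bmod t^m\}
\]
is the union of the images of at most $Cq^{\varepsilon m}$ maps $\varphi\in\OO[T_1,\dots,T_n]^n$ of degree at most $D$, for which every coefficient of every $f_i\circ\varphi$ is divisible by $t^m$.
\end{corollary}

\begin{corollary}\label{cor:var}
Let $X$ be a closed subvariety of $\mathbb{A}^n_F$ of dimension at most $d$, and let $\varepsilon>0$. For every $\delta$ there are at most $C(X,\varepsilon)\delta^{-\varepsilon}$ charts, each satisfying the equations of $X$, such that every point of $X(F)\cap\OO^n$ lies within $\delta$ of one of their images.
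\end{corollary}

We end the introduction with an application. Let $N_m$ be the number of common zeros of $f_1,\dots,f_b$ in $(\OO/t^m)^n$. Over $p$-adic fields the series $\sum N_mZ^m$ is rational \cite{Igusa,Denef}, and it follows that $N_m^{1/m}$ converges. In positive characteristic, rationality is a long-standing open problem, known for special classes such as nondegenerate polynomials \cite{ZG}. In general one has the upper bounds of \cite{GH}, and, assuming resolution of singularities, a comparison between growth in $m$ and growth under extension of the residue field \cite{AGKS}. For a finite extension $E$ of $F$, let $V_E(m)$ be the Haar probability measure of the set of $x\in\OO_E^n$ at which all the $f_i$ are divisible by $t^m$. Thus $V_F(m)=q^{-mn}N_m$. We also write $\ord A=-\log_q\|A\|$.

\begin{theorem}\label{growth}
Let $f_1,\dots,f_b\in\OO[x]$ have degree at most $b$, and suppose that they are not all zero.
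\begin{enumerate}
\item[(i)] For each $\varepsilon>0$ there is $C=C(q,n,b,\varepsilon)$ such that, for all $m$ and all finite extensions $E$ of $F$,
\[
V_E(m)\geq\big(C^{-1}q^{-\varepsilon m}V_F(m)\big)^{[E:F]}.
\]
\item[(ii)] If the $f_i$ have coefficients in $\Fq$, then
\begin{equation}\label{sigma}
\lim_{m\to\infty}N_m^{1/m}=q^{n-\sigma},\qquad\text{where}\quad
\sigma=\inf_\varphi\frac{\ord(\det d\varphi)}{\min_i\ord(f_i\circ\varphi)}.
\end{equation}
The infimum is over all $\varphi\in\OO[T_1,\dots,T_n]^n$ for which $\det d\varphi\neq0$ and the denominator is positive, and $\inf\emptyset=\infty$.
\end{enumerate}
\end{theorem}

Examples in \cite{GH} show that the threshold for integrability of $|f|^{-s}$ can drop when the field is extended. Part (i) shows that it can never rise. Formula \eqref{sigma} takes the place of the usual expression for the threshold in terms of a resolution.

\subsubsection*{Structure of the paper}
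Section \ref{sec:affine} reduces Theorem \ref{main} to a lemma on generic points, and proves that lemma when $c=0$. This already gives Corollary \ref{cor:cong}. In Section \ref{sec:general} we extend the lemma to all $c$, which completes the proofs of Theorem \ref{main} and Corollary \ref{cor:var}. Section \ref{sec:count} contains the proof of Theorem \ref{growth} and an example.

\section{Outline of the proof and the case of affine space}\label{sec:affine}

Near a given point we shall choose coordinates $g_1,\dots,g_d$, from a finite list of rational functions, so that their logarithmic Jacobian is nearly maximal. By Cramer's rule the derivations $g_i\,\partial/\partial g_i$ are then nearly contractive. In characteristic $p$ these derivations determine the expansion of a function in monomials in $g$ with $p$th power coefficients, and so that expansion has little cancellation. Iterating, we write $x$ as a polynomial in $t$ and $g$ whose coefficients are $Q$th powers, where $Q$ is a large power of $p$. Knowing a quantity to relative accuracy $\rho$ determines its $Q$th power to relative accuracy $\rho^Q$. The coefficients may therefore be frozen on each piece of a very coarse partition, and this produces the charts.

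Maximising a determinant in this way is Auerbach's classical device. The quantity that we maximise is a finite counterpart of Temkin's K\"ahler seminorm \cite{Temkin}, and related invariants of valuations were expressed through the Frobenius map by Canton \cite{Canton}. No results from those papers are needed.

We use two standard facts. The first is Hensel's lemma. Let $R$ be $\OO$ or $\OT$, let $G$ be a system of $k$ polynomials in $k$ variables over $R$, and let $y_0\in R^k$. Suppose that $\det dG(y_0)$ is a unit times some $a\in\OO$, and that $\|G(y_0)\|<|a|^2$. Then $G$ has a unique zero $y\in R^k$ with $\|y-y_0\|<|a|$, and this zero satisfies $\|y-y_0\|\leq\|G(y_0)\|/|a|$. In particular, each $x_0\in X_\delta$ has a chart $\gamma=\gamma_{x_0}$ with
\begin{equation}\label{gamma}
\gamma'(T)=x_0'+t^{3m}T,\qquad P\circ\gamma=0,\qquad\gamma(0)=x_0,\qquad\|\gamma-x_0\|\leq\delta^2.
\end{equation}
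Throughout, a prime on a point or a map denotes its first $d$ components.

The second fact is that a polynomial $A\in F[T_1,\dots,T_d]$ of degree at most $B$ satisfies
\begin{equation}\label{remez}
\int_{\OO^d}|A|\geq2^{-dB}\|A\|.
\end{equation}
Indeed, if $a$ is algebraic over $F$ and $|a|\leq1$, then $|z-a|\geq|z-a_0|$ on $\OO$, where $a_0$ is a point of $\OO$ nearest to $a$. Hence $\int_\OO\log|z-a|\,dz\geq-(\log q)/(q-1)\geq-\log2$. Factorising in one variable at a time gives $\int\log|A|\geq\log\|A\|-dB\log2$, and \eqref{remez} follows from Jensen's inequality. Note that the constant is independent of $q$.

The next lemma moves a point of $X_\delta$ into general position.

\begin{lemma}\label{generic}
Let $\cA\subset F[x]$ consist of at most $B$ polynomials, of degree at most $B$. There are a constant $C=C(q,n,b,B)$, a set $W\subset\OO^d$ of at most $C$ points, and a set $\cV$ of at most $Cm$ real numbers, with the following property. For every $x_0\in X_\delta$ there is $w\in W$ such that, with $\gamma=\gamma_{x_0}$,
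\[
\|A\circ\gamma\|\leq C|A(\gamma(w))|\qquad\text{and}\qquad|A(\gamma(w))|\in\cV\qquad\text{for all }A\in\cA.
\]
\end{lemma}

\begin{proof}[Proof when $c=0$]
Here $A\circ\gamma=A(x_0+t^{3m}T)$ is a polynomial, and
\begin{equation}\label{range}
\delta^{3B}\|A\|\leq\|A\circ\gamma\|\leq\|A\|.
\end{equation}
Scale each nonzero $A\circ\gamma$ to have norm $1$, and let $\Pi$ be the product of the results. By \eqref{remez} there is $w\in\OO^d$ with $|\Pi(w)|\geq2^{-dB^2}$. No factor exceeds $1$ in absolute value, so each factor obeys the same lower bound. Moving $w$ by less than $2^{-dB^2}$ does not change $|\Pi(w)|$, so $w$ may be taken from a fixed finite set. The existence of $\cV$ now follows from \eqref{range}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Lemma \ref{generic}]
We allow any $c\geq0$. We may assume that $\varepsilon\leq1$ and that $\Delta$ is not the zero polynomial. The word \emph{bounded}, and the letter $C$, refer to bounds depending only on $q$, $n$, $b$ and $\varepsilon$. For bounded $m$ the charts \eqref{gamma} suffice, taking one for each residue class modulo $t^{3m}$ that meets $X_\delta$. We therefore suppose that $m$ is large.

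Let $K=\lceil16n^3p^2/\varepsilon\rceil$, and let $Q=p^e$ be the least power of $p$ with $Q\geq K$. Put
\[
\Lambda=\delta^{-4d/K},\qquad L=\Lambda^{dp},
\]
and let $\rho=q^{-\ell}$ be the largest integer power of $q$ with $\rho\leq L^{-2p}$. Then
\begin{equation}\label{params}
1>\rho\geq q^{-1}\delta^{\varepsilon/(2n)}\geq\delta,\qquad L^{-pQ}\leq\delta^{16d},\qquad(\rho L)^Q\leq\delta^{24d}.
\end{equation}

\medskip
\noindent\emph{Step 1: a finite list of functions.}
Let $\partial_1,\dots,\partial_d$ be the $F$-derivations of $F(x)$ that annihilate $P_1,\dots,P_c$ and are dual to $x_1,\dots,x_d$. For $g\in F(x)^d$ put
\[
J(g)=\det\frac{\partial(g,P)}{\partial x}=\Delta\det(\partial_kg_i).
\]
When $J(g)\neq0$ we associate two kinds of operator with $g$. The first are the derivations
\[
\theta_iu=g_i\,\frac{J(g_1,\dots,g_{i-1},u,g_{i+1},\dots,g_d)}{J(g)},\qquad1\leq i\leq d.
\]
These satisfy $\theta_ig_i=g_i$, and $\theta_i$ annihilates $F$, the $P_k$ and the other $g_k$. The second come from the unique expansion
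\begin{equation}\label{pbasis}
u=\sum_{i,\alpha,\beta}t^ig^\alpha P^\beta u_{i\alpha\beta}^{\,p},\qquad u_{i\alpha\beta}\in F(x),
\end{equation}
in which $i$ and the entries of $\alpha$ and $\beta$ run from $0$ to $p-1$. We set $\lambda_{i\alpha}u=u_{i\alpha0}$.

To justify \eqref{pbasis}, let $R$ be the local ring of affine space at a point of $F^n$ where $g$ is regular and $J(g)$ does not vanish. It is free of rank $p^{n+1}$ over its subring $R^p$, with basis the monomials $t^ix^\kappa$ whose exponents are less than $p$. After subtracting constants, $g$ and $P$ form a regular system of parameters for $R$. So the monomials $t^ig^\alpha P^\beta$ span $R$ modulo the ideal generated by the maximal ideal of $R^p$, and by Nakayama's lemma they too form a basis. This proves \eqref{pbasis}. It also shows that the $\lambda_{i\alpha}$, like the $\theta_i$, preserve regularity at such a point.

The degree of $\lambda_{i\alpha}u$, by which we mean the larger of the degrees of its numerator and denominator, is bounded in terms of $p$, $n$ and the degrees of $u$, $g$ and $P$. For the coefficients in the basis $t^ix^\kappa$ this is clear from the identity $A/A_1=AA_1^{p-1}/A_1^p$. The $u_{i\alpha\beta}$ are obtained from those coefficients by solving a linear system of size $p^{n+1}$, whose entries are the corresponding coefficients of the $t^ig^\alpha P^\beta$.

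Let $\cS_0=\{x_1,\dots,x_n,P_1,\dots,P_c,\Delta,f_1,\dots,f_b\}$. Given $\cS_j$, form $\cS_{j+1}$ by adjoining, for each $g\in\cS_j^d$ with $J(g)\neq0$, every function obtained from a member of $\cS_0$ by at most $e+dp$ applications of the operators associated with $g$. The cardinality of $\cS_K$ and the degrees of its members are bounded.

Apply Lemma \ref{generic} to the numerators and denominators, in lowest terms, of the members of $\cS_K$. For each $x_0\in X_\delta$ fix a suitable $w$. From now on $x$ denotes the point $\gamma_{x_0}(w)$, which satisfies $P(x)=0$ and $|\Delta(x)|\geq\delta$. The derivative of $A\circ\gamma$ with respect to $T_k$ is $t^{3m}(\partial_kA)\circ\gamma$, and its norm is at most $\|A\circ\gamma\|$. Hence every $u\in\cS_K$ that is regular at $x$ satisfies
\begin{equation}\label{crude}
|\partial_ku(x)|\leq C\delta^{-3}|u(x)|.
\end{equation}
Moreover, $|u(x)|$ takes at most $Cm^2$ values as $x_0$ varies.

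\medskip
\noindent\emph{Step 2: the choice of coordinates.}
Fix $x_0$, and define
\[
a_j=\max_g\Big|\det\Big(\frac{\partial_kg_i}{g_i}\Big)(x)\Big|,
\]
where $g$ runs over the elements of $\cS_j^d$ whose components are regular and nonzero at $x$. By \eqref{crude} the first $d$ coordinates of $x$ are nonzero, so $a_0\geq1$. Also $a_K\leq(C\delta^{-3})^d\leq\delta^{-4d}=\Lambda^K$. There is thus some $j<K$ for which $a_{j+1}\leq\Lambda a_j$. Fix such a $j$, and fix $g\in\cS_j^d$ attaining $a_j$. Then $J(g)(x)\neq0$, and
\begin{equation}\label{cramer}
|\theta_iu(x)|\leq\Lambda|u(x)|
\end{equation}
for every $u\in\cS_{j+1}$ that is regular at $x$. Indeed, if $u(x)\neq0$ then replacing $g_i$ by $u$ multiplies the determinant by $\theta_iu/u$, and the result is at most $a_{j+1}$. If $u(x)=0$ then the $\partial_ku$, and hence $\theta_iu$, vanish at $x$ by \eqref{crude}.

\medskip
\noindent\emph{Step 3: Taylor coefficients.}
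Let $u$ be obtained from a member of $\cS_0$ by fewer than $e$ applications of the $\lambda_{i\alpha}$. Write $u_\alpha$ for the sum of the terms in \eqref{pbasis} with a given $\alpha$. Since $\theta_ku_\alpha=\alpha_ku_\alpha$, we have
\[
u_\alpha=\prod_{k=1}^d\big(1-(\theta_k-\alpha_k)^{p-1}\big)u,
\]
and repeated use of \eqref{cramer} gives $|u_\alpha(x)|\leq L|u(x)|$. Now $P(x)=0$, and so
\[
u_\alpha(x)=g(x)^\alpha\sum_{i<p}t^i\big(\lambda_{i\alpha}u(x)\big)^p.
\]
The nonzero terms of this sum have distinct valuations modulo $p$. Each of the terms $t^ig^\alpha(\lambda_{i\alpha}u)^p$ therefore has absolute value at most $L|u(x)|$ at $x$.

We iterate, losing the factor $L^{1+p+\dots+p^{s-1}}\leq L^{p^s}$ in $s$ steps. For $u\in\cS_0$ and $1\leq s\leq e$ this gives, in the local ring at $x$,
\begin{equation}\label{frob}
u\equiv\sum_{i,\alpha}t^ig^\alpha\big(u^{(s)}_{i\alpha}\big)^{p^s}\bmod(P),\qquad
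\big|t^ig(x)^\alpha u^{(s)}_{i\alpha}(x)^{p^s}\big|\leq L^{p^s}|u(x)|.
\end{equation}
Here $i$ and the entries of $\alpha$ run from $0$ to $p^s-1$. The functions $u^{(s)}_{i\alpha}$ lie in $\cS_K$, are regular at $x$, and depend only on $u$ and $g$.

The completed local ring of $\{P=0\}$ at $x$ is $F[[S_1,\dots,S_d]]$, where $g_k=g_k(x)(1+S_k)$. Let $\hat u=\sum c_\kappa S^\kappa$ be the image of $u\in\cS_0$ in this ring. A $p^s$th power is congruent to its constant term modulo $(S_1^{p^s},\dots,S_d^{p^s})$, so \eqref{frob} yields
\begin{equation}\label{taylor}
\hat u\equiv\sum_{i,\alpha}t^ig(x)^\alpha(1+S)^\alpha u^{(s)}_{i\alpha}(x)^{p^s}\bmod\big(S_1^{p^s},\dots,S_d^{p^s}\big).
\end{equation}
Given $\kappa\neq0$ with entries less than $Q$, take the least $s$ such that $p^s$ exceeds every entry. Then $p^s\leq p|\kappa|$, where $|\kappa|$ is the sum of the entries, and we obtain
\begin{equation}\label{coeff}
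|c_\kappa|\leq L^{p|\kappa|}|u(x)|.
\end{equation}

Let $\xi_{i\alpha}$ be the vector of the functions $u^{(e)}_{i\alpha}$ as $u$ runs through the $n$ coordinate functions. With powers and products of vectors taken componentwise, define
\[
\Psi_x(z)=\sum_{i,\alpha}t^iz^\alpha\xi_{i\alpha}(x)^Q,\qquad\psi_x(T)=\Psi_x\big(g(x)(1+t^\ell T)\big).
\]
The map $\psi_x$ has degree less than $Q$ in each variable. By \eqref{taylor} it is the truncation, modulo $I=(T_1^Q,\dots,T_d^Q)$, of the Taylor series of the coordinate functions at $S=t^\ell T$. In particular $\psi_x(0)=x$, and
\begin{equation}\label{jac}
|\det d\psi_x'(0)|=\rho^d/a_j\geq\delta^{5d}.
\end{equation}

By \eqref{coeff}, the coefficient of $T^\kappa$ in $\psi_x$ is at most $(\rho L^p)^{|\kappa|}\leq L^{-p|\kappa|}$ in absolute value. The polynomials with this property form an $\OO$-algebra, which therefore contains $u\circ\psi_x$ for every $u\in\cS_0$. So the coefficients in $u\circ\psi_x$ of the monomials belonging to $I$ are at most $L^{-pQ}$. The remaining coefficients agree with those of $\hat u(t^\ell T)$, and apart from the constant term they are at most $L^{-p}|u(x)|$, again by \eqref{coeff}. Since nonzero absolute values are powers of $q$, we conclude that
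\begin{equation}\label{level}
\|u\circ\psi_x-u(x)\|\leq\max\big(q^{-1}|u(x)|,\delta^{16d}\big),\qquad u\in\cS_0.
\end{equation}

\medskip
\noindent\emph{Step 4: a coarse partition.}
Let $x_0,\tilde x_0\in X_\delta$, with associated points $x,\tilde x$. Call them equivalent if they have the same $w$, $j$ and $g$, if the same members of $\cS_K$ are regular at $x$ and at $\tilde x$, and if
\begin{equation}\label{equiv}
|u(\tilde x)-u(x)|\leq\rho|u(x)|
\end{equation}
for all these members. This is an equivalence relation, since $\rho<1$. We claim that it has at most $C\delta^{-\varepsilon}$ classes.

At the cost of a factor $Cm^C$, we may fix $w$, $j$, $g$, the set of regular members of $\cS_K$, and their absolute values at $x$. Let $u_1,\dots,u_N$ be those with nonzero value, multiplied by constants so that these absolute values are $1$. Inequivalent points then give different vectors $(u_1(x),\dots,u_N(x))$ modulo $t^\ell$. We count these vectors by interpolation; sharper bounds of this kind, over $\mathbb{Z}_p$, are due to Serre and Oesterl\'e \cite{Oesterle}.

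Let $\Gamma\subset\OO$ be the additive group of polynomials in $t$ of degree less than $\ell$, and for $a\in\Gamma$ put
\[
E_a(z)=\prod_{a_1\in\Gamma\setminus\{a\}}\frac{z-a_1}{a-a_1}.
\]
If $z\equiv a\bmod t^\ell$ then $E_a(z)\in1+t\OO$. If $z\equiv a_2\bmod t^\ell$ with $a_2\in\Gamma\setminus\{a\}$, then $|E_a(z)|=|z-a_2|/|a-a_2|<1$, because $\prod_{a_1\neq a}|a-a_1|$ does not depend on $a$. Take $M$ inequivalent points, and for each of them form the rational function $\prod_\nu E_{a^\nu}(u_\nu)$, where $(a^\nu)\in\Gamma^N$ is its vector of residues. The matrix of values of these $M$ functions at the $M$ points is the identity modulo $t$, so the functions are linearly independent. After multiplication by a common denominator they become polynomials in $n$ variables of degree at most $Cq^\ell$. Hence $M\leq C\rho^{-n}\leq C\delta^{-\varepsilon/2}$, and the claim follows.

\medskip
\noindent\emph{Step 5: one chart for each class.}
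Fix a representative $x_0$ of a class. By \eqref{level}, the map $\psi^*=\psi_x-(t^{3m}w,0)$ satisfies $\|P\circ\psi^*\|\leq\delta^3$ and $\Delta\circ\psi^*\in\Delta(x)(1+t\OT)$. Hensel's lemma, applied in the variables $x''$, gives a chart $\varphi$ with
\[
\varphi'=\psi_x'-t^{3m}w,\qquad P\circ\varphi=0,\qquad\|\varphi-\psi_x\|\leq\delta^2.
\]
Properties (i) and (iii) hold, with $D=nQ$. By \eqref{level}, a member $u$ of $\cS_0$ is level on $\varphi$ if $|u(x)|\geq\delta$, and otherwise $\|u\circ\varphi\|<\delta$. This gives (ii). Taking $u=\Delta$, it also shows that the image of $\varphi$ lies in $X_\delta$.

It remains to show that the image contains every $\tilde x_0$ equivalent to $x_0$. By \eqref{equiv} we may write $g(\tilde x)=g(x)(1+t^\ell\tilde T)$ with $\tilde T\in\OO^d$. Since
\[
\xi_{i\alpha}(x)^Q-\xi_{i\alpha}(\tilde x)^Q=\big(\xi_{i\alpha}(x)-\xi_{i\alpha}(\tilde x)\big)^Q,
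\]
it follows from \eqref{frob}, \eqref{equiv} and \eqref{params} that
\[
\big\|\psi_x(T)-\Psi_{\tilde x}\big(g(x)(1+t^\ell T)\big)\big\|\leq(\rho L)^Q\leq\delta^{24d}.
\]
The second polynomial here is $\psi_{\tilde x}(U(T-\tilde T))$, where $U$ is the diagonal matrix whose entries are the units $(1+t^\ell\tilde T_k)^{-1}$. Using \eqref{jac} for $\tilde x$, we find that
\[
|\psi_x(\tilde T)-\tilde x|\leq\delta^{24d}\qquad\text{and}\qquad|\det d\psi_x'(\tilde T)|\geq\delta^{5d}.
\]
Hensel's lemma provides $T^*\in\OO^d$ with $\psi_x'(T^*)=\tilde x'$ and $|T^*-\tilde T|\leq\delta^{19d}$, so that $|\psi_x(T^*)-\tilde x|\leq\delta^{19d}$. Recall that $\tilde x'=\tilde x_0'+t^{3m}w$ and $|\tilde x-\tilde x_0|\leq\delta^2$. Thus $\varphi(T^*)$ and $\tilde x_0$ are zeros of $P$ which have the same first $d$ coordinates and lie within $\delta^2$ of each other. By the uniqueness in Hensel's lemma, they are equal.
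\end{proof}

Theorem \ref{main} is now established for $c=0$. To obtain Corollary \ref{cor:cong}, retain the charts whose images meet the set of solutions. By (ii), each of them satisfies $\|f_i\circ\varphi\|\leq\delta$ for every $i$.

\section{Generic points on a variety and the proof of Theorem \ref{main}}\label{sec:general}

When $c>0$ the function $A\circ\gamma$ is a power series rather than a polynomial, and its norm may be far smaller than $\|A\|$. We control it by means of an algebraic equation that does not depend on $x_0$.

\begin{proof}[Proof of Lemma \ref{generic}]
In this proof, bounds may depend on $q$, $n$, $b$ and $B$. Let $A\in\cA$. Counting dimensions shows that the $n+1$ polynomials $x',P,A$ in $n$ variables satisfy a nontrivial polynomial relation
\[
\sum_\beta P^\beta G_\beta(x',A)=0
\]
of bounded degree, say at most $B_1$. Choose $\beta$ with $|\beta|$ minimal subject to $G_\beta\neq0$, and write $G_\beta(x',Z)=\sum_kh_k(x')Z^k$. At any $x_0\in X_\delta$ the functions $x'-x_0'$ and $P$ are formal coordinates. Expanding the relation in these coordinates and taking the coefficient of $P^\beta$, we see that
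\begin{equation}\label{relation}
\sum_k(h_k\circ\gamma')(A\circ\gamma)^k=0.
\end{equation}

Suppose that $A\circ\gamma\neq0$. Two of the nonzero terms in \eqref{relation} must have the same norm, and the Gauss norm is multiplicative. Hence
\[
\|A\circ\gamma\|^{l-k}=\|h_k\circ\gamma'\|\big/\|h_l\circ\gamma'\|
\]
for some $k<l$ with $h_k,h_l\neq0$. Applying \eqref{range} to $h_k$ and $h_l$, with $B_1$ in place of $B$, we deduce that $\|A\circ\gamma\|$ takes at most $Cm$ values as $x_0$ varies.

Next, scale $A\circ\gamma$ to a series $U$ of norm $1$, and let $\bar U\in\Fq[T]$ be its reduction modulo $t$. Rewrite \eqref{relation} as an equation for $U$, scale it so that the largest norm of a coefficient is $1$, and reduce it modulo $t$. The result is a nontrivial equation for $\bar U$ whose coefficients are polynomials in $T$ of degree at most $B_1$. Since $\bar U$ divides the lowest nonzero coefficient, it has degree at most $B_1$.

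Let $\Pi$ be the product of the series $U$, over all $A\in\cA$ with $A\circ\gamma\neq0$. Then $\|\Pi\|=1$, and $\Pi$ has a unit coefficient in some degree at most $B_2=BB_1$. Fix an integer $s$ with $q^{-s}<2^{-dB_2}$. In $\Pi(t^sT)$, the part of degree at most $B_2$ has norm at least $q^{-sB_2}$, while the remainder has norm at most $q^{-s(B_2+1)}$. By \eqref{remez} there is $w\in t^s\OO^d$ such that
\[
|\Pi(w)|\geq2^{-dB_2}q^{-sB_2}.
\]
As in the case $c=0$, every factor $U$ obeys the same bound, and $w$ may be taken from a fixed finite set. Each $|A(\gamma(w))|$ is then within a bounded factor of $\|A\circ\gamma\|$, which gives the set $\cV$.
\end{proof}

This completes the proof of Theorem \ref{main}. To pass to singular varieties we use Greenberg's theorem \cite{Greenberg}: for any finite system of polynomials over $\OO$ there is an integer $a\geq1$ such that, for all $m\geq1$, every solution modulo $t^{am}$ is congruent modulo $t^m$ to an exact solution in $\OO^n$.

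\begin{proof}[Proof of Corollary \ref{cor:var}]
We argue by induction on $\dim X$, the case of dimension zero being trivial. Replacing $X$ by the irreducible components of the Zariski closure of $X(F)\cap\OO^n$, we may suppose that $X$ is integral, with a dense set of rational points. Since a chart in fewer variables is also a chart in $d$ variables, we may take $d=\dim X$.

Some rational point of $X$ is regular, and hence smooth. After permuting the coordinates, we can therefore find $P_1,\dots,P_c,h\in\OO[x]$ such that $f=h\Delta$ does not vanish identically on $X$, and $X$ coincides with $\{P=0\}$ where $f\neq0$. Let $Y=X\cap\{f=0\}$, and let $a$ be given by Greenberg's theorem for the equations of $Y$.

An integral point of $X$ with $|f|\leq\delta^a$ lies within $\delta$ of an integral point of $Y$, and is dealt with by the inductive hypothesis. The other integral points belong to $X_{\delta^a}$. By Theorem \ref{main}, with $\varepsilon/a$ in place of $\varepsilon$, they are covered by at most $C\delta^{-\varepsilon}$ charts $\varphi$ with $P\circ\varphi=0$ and $f\circ\varphi\neq0$. As $\OT$ is a domain, each such chart satisfies the equations of $X$.
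\end{proof}

\section{Counting solutions, and an example}\label{sec:count}

The reason that Corollary \ref{cor:cong} controls volumes is that a polynomial family of solutions persists over every extension of $F$.

\begin{lemma}\label{volume}
Let $\varphi\in\OO[T_1,\dots,T_n]^n$ have degree at most $D$, where $D\geq1$. Let $E$ be an extension of $F$ of degree $k$, and let $\mu_E$ be the Haar probability measure on $\OO_E^n$. Then
\[
D^{-n}2^{-n^2D}\|\det d\varphi\|^k\leq\mu_E\big(\varphi(\OO_E^n)\big)\leq\|\det d\varphi\|^k.
\]
\end{lemma}

\begin{proof}
The normalised absolute value of $E$ restricts to $|\cdot|^k$ on $F$. By B\'ezout's theorem, a point has at most $D^n$ preimages at which $\det d\varphi\neq0$. The lower bound thus follows from the change of variables formula, together with \eqref{remez} for the field $E$.

For the upper bound, divide $\OO_E^n$ into $r^{-n}$ balls of radius $r$. The image of the ball with centre $T_0$ lies within $r^2$ of its image under the affine approximation to $\varphi$ at $T_0$. Putting $d\varphi(T_0)$ in Smith normal form shows that this set has measure at most $r^n\max(|\det d\varphi(T_0)|_E,r)$. We sum over the balls and let $r\to0$.
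\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Fix $m$ with $V_F(m)>0$. By Corollary \ref{cor:cong} and Lemma \ref{volume}, there is a map $\varphi$ of degree at most $D$ such that
\begin{equation}\label{large}
\min_i\ord(f_i\circ\varphi)\geq m\qquad\text{and}\qquad\|\det d\varphi\|\geq C^{-1}q^{-\varepsilon m}V_F(m).
\end{equation}
All the $f_i$ are divisible by $t^m$ on $\varphi(\OO_E^n)$, so part (i) follows from the lower bound in Lemma \ref{volume}.

We turn to (ii). By \eqref{large} and the definition of $\sigma$ we have $V_F(m)\leq Cq^{(\varepsilon-\sigma)m}$ for every $m$, and so $\limsup N_m^{1/m}\leq q^{n-\sigma}$. Conversely, let $\varphi$ be any map allowed in \eqref{sigma}, and put
\[
\nu=\ord(\det d\varphi),\qquad N=\min_i\ord(f_i\circ\varphi).
\]
Both are finite, since $\varphi$ is dominant. Take $E=\Fq((t^{1/k}))$. The $\Fq$-isomorphism from $E$ to $F$ that sends $t^{1/k}$ to $t$ fixes the $f_i$, and therefore $V_E(N)=V_F(kN)$. Lemma \ref{volume} now gives
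\[
V_F(kN)\geq c_\varphi\,q^{-k\nu}\qquad\text{for all }k\geq1,
\]
where $c_\varphi>0$ is independent of $k$. Since $V_F(m)$ is nonincreasing in $m$, it follows that $\liminf N_m^{1/m}\geq q^{n-\nu/N}$. Taking the infimum of $\nu/N$ completes the proof.
\end{proof}

To see that the number of charts in Theorem \ref{main} must grow, take $c=0$ and $f=x_1\cdots x_n$. If the image of a chart contains a point with $|f|\geq\delta$, then $f$ is level on that chart. The units of $\Fq[T]$ are the nonzero constants, so each $x_i$ is level on it too, and $|x_1|,\dots,|x_n|$ are constant on its image. On the set where $|f|\geq\delta$, this vector of absolute values takes
\[
\binom{m+n}{n}\geq\frac{(\log_q(1/\delta))^n}{n!}
\]
different values. At least this many charts are therefore needed.

\begin{remark*}
It is natural to expect that a power of $\log(1/\delta)$ always suffices in Theorem \ref{main}, and that $N_m^{1/m}$ converges when the coefficients of the $f_i$ involve $t$. Our arguments give neither statement, and they leave open the rationality of $\sigma$ and of the series $\sum N_mZ^m$.
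\end{remark*}

\end{document}
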